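\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\bp}{{\bar\partial}}
\newcommand{\eps}{\epsilon}
\newcommand{\hZ}{\widehat Z}
\newcommand{\Li}{\operatorname{Li}_2}
\newcommand{\detp}{\operatorname{det}'}
\newcommand{\deto}{\operatorname{det}_1}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newenvironment{proof}[1][Proof]{\medskip\noindent{\bf #1:}\hspace*{1em}}{\hspace*{\fill}$\square$\medskip}

\begin{document}
\title{Sharp bounds for the Laplacian and $\bp$ determinants of planar graphs}
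\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Kenyon expressed the logarithms of the determinants of the Laplacian and $\bp$ operators of a periodic isoradial graph as sums of local terms. We prove that his sum for the Laplacian is an upper bound on every planar graph, with arbitrary conductances. A periodic graph attains the bound if and only if it is isoradial.

For $\bp$ we split isoradiality into two conditions, one of which makes the local sum a lower bound and the other an upper bound. Together the bounds extend both formulas to nonperiodic isoradial graphs, with an explicit boundary error.

It follows that a planar graph with $m$ edges has fewer than $(1.7916\ldots)^m$ spanning trees, as conjectured by Kenyon, and that a simple planar graph with $n$ vertices has fewer than $(5.0295\ldots)^n$. Both constants are optimal.
\end{abstract}

\section{Introduction}
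Let $\G$ be a finite connected planar graph with a positive conductance $c_e$ on each edge, and let $\Delta$ be its Laplacian. The {\bf reduced determinant} $\detp\Delta$ is obtained by deleting the row and column of one vertex. By Kirchhoff's theorem it is the weighted number of spanning trees. If $\G$ is bipartite with edge weights $\nu$, we write $Z(\G)$ or $Z(\G,\nu)$ for the weighted number of perfect matchings. By Kasteleyn's theorem this is the modulus of the determinant of the $\bp$ (or Kasteleyn) matrix from black to white vertices.

Kenyon \cite{K02} computed both determinants on a periodic isoradial graph with rhombus half-angles $\theta_e$ and weights $c_e=\tan\theta_e$, $\nu_e=2\sin\theta_e$. Their logarithms per fundamental domain are $\sum_ef_T(\theta_e)$ and $\sum_ef_D(\theta_e)$, where
\begin{align*}
f_T(\theta)&=\frac2\pi\Big(L(\theta)+L\big(\frac\pi2-\theta\big)\Big)+\frac{2\theta}\pi\log\tan\theta,\\
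f_D(\theta)&=\frac1\pi L(\theta)+\frac\theta\pi\log(2\sin\theta),
\end{align*}
and $L(x)=-\int_0^x\log(2\sin t)\,dt$ is the Lobachevsky function.

Every conductance is the tangent of an acute angle, so the first sum makes sense for any network. Our main result compares it with the determinant, assuming nothing but planarity.

\begin{thm}\label{finite}
Let $\G_T$ be a finite connected planar graph with at least one edge, with arbitrary conductances $c_e=\tan\theta_e$, $0<\theta_e<\pi/2$. Then
$$\log\detp\Delta<\sum_{\text{edges }e}f_T(\theta_e).$$
\end{thm}

For a connected, doubly periodic planar graph with fundamental domain $\G_1$, let $\log\deto\Delta$ be the limit of $|\HH_n|^{-1}\log\detp\Delta_{\HH_n}$ along a F\o lner sequence of finite connected subgraphs $\HH_n$. Here $|\cdot|$ counts vertices. The limit exists and is independent of the sequence \cite{BP,Ly}.

\begin{thm}\label{periodic}
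Let $\G_T$ be a periodic planar graph with arbitrary periodic conductances $c_e=\tan\theta_e$, $0<\theta_e<\pi/2$. Then
$$\log\deto\Delta\le\frac1{|\G_1|}\sum_{e\in\G_1}f_T(\theta_e).$$
Equality holds if and only if the $\theta_e$ are the half-angles of an isoradial embedding of $\G_T$.
\end{thm}

Thus Theorem 1.1 of \cite{K02} is exactly the case of equality in a general inequality.

Given angles $\theta_e$ on the edges of a planar graph, call a vertex {\bf flat} if $\sum\theta_e=\pi$ over its edges, and call a face {\bf flat} if $\sum(\frac\pi2-\theta_e)=\pi$ over its edges. In an isoradial graph all vertices and faces are flat. For $\bp$ the two kinds of flatness give opposite inequalities.

\begin{thm}\label{dimers}
Let $\G_D$ be a finite connected bipartite planar graph with weights $\nu_e=2\sin\theta_e$, $0<\theta_e<\pi$, in which all white vertices are flat.
\begin{enumerate}
\item[(a)] If all black vertices are flat, then $\log Z(\G_D)\ge\sum_ef_D(\theta_e)$.
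\item[(b)] If all bounded faces are flat, then $\log Z(\G_D-B_0)\le\sum_ef_D(\theta_e)$ for every set $B_0$ of black vertices on the outer face.
\end{enumerate}
Both sums are over all edges of $\G_D$.
\end{thm}

On an isoradial graph the two bounds meet, up to boundary terms. No periodicity or ergodicity is needed for this.

\begin{thm}\label{nonperiodic}
Let $C$ be a simple cycle in any isoradial graph with half-angles in $(0,\pi/2)$, and let $\HH$ be the subgraph on and inside $C$. Then
$$0<\sum_{e\in\HH}f_T(\theta_e)-\log\detp\Delta_\HH\le\sum_{e\in C}\Big(2+\frac12|\log c_e|\Big).$$
If $\HH$ is bipartite, put $Z^{\rm free}=\sum_IZ(\HH-I)$, summed over all sets $I$ of vertices of $C$. Then
$$\Big|\log Z^{\rm free}-\sum_{e\in\HH}f_D(\theta_e)\Big|\le|C|.$$
\end{thm}

Constant angles give the following extremal results.

\begin{cor}\label{counts}
\begin{enumerate}
\item[(i)] A planar graph with $m\ge1$ edges has fewer than $\exp(\frac4\pi L(\frac\pi4)m)=(1.7916\ldots)^m$ spanning trees.
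\item[(ii)] A simple planar graph with $n$ vertices has fewer than $\exp(\frac{15}\pi L(\frac\pi3)n)=(5.0295\ldots)^n$ spanning trees.
\item[(iii)] A $d$-regular bipartite planar graph with $2n$ vertices has at least $\exp(\frac d\pi L(\frac\pi d)n)$ perfect matchings. This is $(1.3813\ldots)^n$ for $d=3$ and $(1.7916\ldots)^n$ for $d=4$.
\end{enumerate}
The four numerical constants are optimal.
\end{cor}

Part (i) answers the planar case of \cite[Problem 2]{K96}. It is stated as Kenyon's conjecture in \cite{CKP}, where it is shown to be equivalent to the inequality $2\pi\log\det(K)\le v_{\rm oct}\,c(K)$ for links $K$ with $c(K)$ crossings; $v_{\rm oct}$ is the volume of the regular ideal octahedron. The best earlier constants we know of are $1.8393$ in (i), due to Stoimenow \cite{St}, and $5.2852$ in (ii), due to Buchin and Schulz \cite{BS}. Part (iii) improves, for planar graphs, Schrijver's constants $4/3$ and $27/16$ \cite{Sch}. Theorem \ref{periodic} with $c\equiv1$ proves the upper bound on spanning tree entropy conjectured in \cite{CK}. It also shows, in answer to a question there, that only the square lattice attains it.

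Earlier work on the formulas of \cite{K02} concerns graphs which are periodic, isoradial or nearly isoradial. De Tili\`ere \cite{dT} identified the $\bp$ formula with the dimer free energy. Kenyon and Okounkov \cite{KO} related isoradial weights to Harnack curves of genus zero and found an extremal property of these curves. There is a massive version of the Laplacian formula \cite{BdTR}, and small perturbations of isoradial triangulations are studied in \cite{DS}.

Our proofs use a noncommutative partition function $\hZ$, in a quantum torus of the kind introduced by Goncharov and Kenyon \cite{GK}. The coefficients of its powers are the web evaluations of Murakami, Ohtsuki and Yamada \cite{MOY}, in the loop-counting form due to Robert \cite{Ro}; see \cite{DKOPT} for the corresponding quantum dimer model. Propositions \ref{frob} and \ref{level} are versions of known properties of these evaluations at roots of unity (for the second see \cite{LGJ}), and we prove them directly. The trial function in section \ref{trial} is a semiclassical form of Faddeev's quantum dilogarithm, as it appears in \cite{AK,KM}. The contribution here is to turn these tools into inequalities for the classical determinants.

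The paper is arranged in six further sections.
\begin{itemize}
\item Section \ref{anglescn}. We define corner angles and a local antisymmetric form which counts oriented cycles.
\item Section \ref{quantumscn}. We compute two powers of $\hZ$ and deduce Theorem \ref{dimers}(a).
\item Section \ref{upperscn}. We realize $\hZ$ as a positive operator and deduce Theorem \ref{dimers}(b).
\item Section \ref{lapscn}. We pass to the Laplacian and prove Theorems \ref{finite} and \ref{periodic}.
\item Section \ref{isoscn}. We prove Theorem \ref{nonperiodic}.
\item Section \ref{countscn}. We prove Corollary \ref{counts} and comment on entropy and volume.
\end{itemize}

\section{Angle functions}\label{anglescn}
\subsection{Conventions}
Planar graphs come with an embedding, and may have loops and multiple edges. An edge which occurs twice around a vertex or face is counted twice. On $[0,\pi]$ we have $L(\pi-x)=-L(x)$ and $|L|\le L(\pi/6)=\frac32L(\pi/3)<0.51$. The definitions give
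\begin{align}
f_D(\theta)+f_D(\pi-\theta)&=\log(2\sin\theta),\label{id1}\\
2f_D(\theta)+2f_D(\tfrac\pi2-\theta)&=f_T(\theta)+\log(2\cos\theta).\label{id2}
\end{align}
Both functions vanish at $0$, and $f_D'=\frac\theta\pi\cot\theta$, $f_T'=4\theta/(\pi\sin2\theta)$. So both are positive on $(0,\pi/2)$, and $f_D\le\frac12\log2$ on $(0,\pi)$.

In sections \ref{anglescn}--\ref{upperscn}, $\G_D$ is a finite connected bipartite planar graph with nonempty edge set $E$, and $B_0$ is a set of black vertices on its outer face. Let $\M$ be the set of perfect matchings of $\G_D-B_0$, which we assume nonempty. We identify edges and matchings with their indicator vectors in $\Z^E$.

\subsection{Corner angles}
A {\bf corner} is a sector between consecutive edges at a white vertex. A system of {\bf corner angles} is a real function $\gamma$ on the corners such that
\begin{equation}\label{corner}
\sum\gamma=2\pi\ \text{ at each white vertex},\qquad \sum(\pi-\gamma)=\pi\ \text{ in each bounded face}.
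\end{equation}
No positivity is required, and such a system always exists. Indeed, the corners are the edges of a connected graph whose nodes are the white vertices and the faces. Condition (\ref{corner}) prescribes the sum of $\gamma$ at every node except the outer face. It can be solved on a spanning tree rooted at that face, starting from the leaves.

Fix $\gamma$. For distinct edges $e,e'$ at the same white vertex, let $\gamma(e,e')$ be the total angle met in turning counterclockwise from $e$ to $e'$, and put
$$\omega(e,e')=1-\frac{\gamma(e,e')}\pi.$$
For all other pairs put $\omega(e,e')=0$. This defines an antisymmetric bilinear form on $\R^E$.

For $M,M'\in\M$ the symmetric difference $M\triangle M'$ is a union of disjoint cycles. Orient them so that the edges of $M$ run from white to black.

\begin{lemma}\label{loop}
The white vertices of a cycle of $M\triangle M'$ contribute a total of $+1$ to $\omega(M,M')$ if the cycle is counterclockwise, and $-1$ if it is clockwise. Hence $\omega(M,M')$ is the signed number of cycles.
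\end{lemma}

\begin{proof}
By antisymmetry we may assume that the cycle is counterclockwise. Let its length be $2\ell$. The vertices strictly inside it are not in $B_0$ and are matched among themselves, so there are $k$ of each colour, for some $k$. Suppose that $I$ edges and $F$ faces lie inside. Euler's formula gives $F=1+I-2k$.

Every edge has one white end, so there are $I+\ell$ corners inside. For a white vertex $w$ on the cycle let $\gamma_w$ be its total inside angle. Summing (\ref{corner}) over the $F$ faces gives
$$\pi(I+\ell)-2\pi k-\sum_w\gamma_w=\pi F,$$
that is, $\sum_w(1-\gamma_w/\pi)=1$. The inside lies to the left of the cycle, so $\gamma_w=\gamma(e,e')$, where $e\in M$ and $e'\in M'$ are the edges at $w$.
\end{proof}

\section{The quantum partition function}\label{quantumscn}
\subsection{Definition}
Fix an integer $N\ge2$ and write $q^t=e^{i\pi t/N}$ for real $t$. Consider the complex algebra with basis $X^m$, $m\in\Z^E$, and product
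$$X^mX^{m'}=q^{\omega(m,m')}X^{m+m'}.$$
It has no zero divisors, as one sees from lexicographically leading terms. The {\bf quantum partition function} is
$$\hZ=\sum_{M\in\M}X^M.$$
The coefficient of $X^m$ in $\hZ^k$ is
\begin{equation}\label{Ak}
A_k(m)=\sum_{M_1+\dots+M_k=m}q^{\sum_{i<j}\omega(M_i,M_j)}.
\end{equation}

\subsection{The power $N$}
\begin{prop}\label{frob}
$\hZ^N=\sum_{M\in\M}X^{NM}$.
\end{prop}

\begin{proof}
Clearly $A_N(NM)=1$. Let $m$ be any other sum of $N$ matchings. The edges with $0<m_e<N$ form a nonempty subgraph $\Gamma$. Choose an edge $e$ on the outer face of $\Gamma$. Split the sum (\ref{Ak}) into parts $A^S$ according to the set $S=\{i:e\in M_i\}$, which has $m_e$ elements.

Suppose that $i<N$, $i\in S$ and $i+1\notin S$, and let $S'$ be obtained by replacing $i$ with $i+1$. In each term of $A^S$, the edge $e$ lies on a cycle of $M_i\triangle M_{i+1}$. Exchanging $M_i$ and $M_{i+1}$ along this cycle is a bijection onto the terms of $A^{S'}$. It preserves $M_i+M_{i+1}$, so by bilinearity the exponent in (\ref{Ak}) changes only through $\omega(M_i,M_{i+1})$.

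The cycle lies in $\Gamma$, so the outer face of $\Gamma$ is outside it. Before the exchange it runs along $e$ from white to black. Its orientation $\sigma=\pm1$ is therefore determined by $e$ and $\Gamma$ alone. The exchange reverses it, and Lemma \ref{loop} gives $A^{S'}=q^{-2\sigma}A^S$.

Thus $A^S$ is a constant times $\prod_{j\in S}q^{-2\sigma j}$. So $A_N(m)$ is a multiple of the coefficient of $t^{m_e}$ in
$$\prod_{j=1}^N(1+q^{-2\sigma j}t)=1-(-t)^N,$$
and this coefficient is zero.
\end{proof}

\subsection{The power $N-1$}
Write $\{j\}=2\sin(\pi j/N)$ and $\{j\}!=\{1\}\cdots\{j\}$. Then $\{0\}!=1$ and $\{N-1\}!=N$.

\begin{prop}\label{level}
Suppose that $B_0=\emptyset$ and that $\G_D$ has $2n$ vertices. If $m\in\Z_{\ge0}^E$ has sum $N-1$ at every vertex, then
$$A_{N-1}(m)=\frac{N^n}{\prod_e\{m_e\}!}.$$
\end{prop}

\begin{proof}
Let $Q=\sum_mN^nX^m/\prod_e\{m_e\}!$, summed over these $m$. We show that $Q\hZ=\sum_MX^{NM}$. Then $Q=\hZ^{N-1}$, by Proposition \ref{frob} and the absence of zero divisors.

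Let $m\ge0$ now have sum $N$ at every vertex. If $m=NM$, the coefficient of $X^m$ in $Q\hZ$ is $N^n/(\{N-1\}!)^n=1$. Otherwise let $E_N$ be the set of edges with $m_e=N$. The sets $W'$ and $B'$ of white and black vertices not covered by $E_N$ are nonempty and of equal size. Every matching $M\le m$ contains $E_N$, and $\omega(m,e)=0$ for $e\in E_N$. Since $\omega(m-M,M)=\omega(m,M)$ and $\{0\}=0$, the coefficient is a multiple of
\begin{equation}\label{coef}
\sum_{M\supset E_N}\ \prod_{e\in M\setminus E_N}q^{\omega(m,e)}\{m_e\}.
\end{equation}

At $w\in W'$ number the edges $e_1,\dots,e_d$ counterclockwise. Put $\varphi(e_1)=0$, $\varphi(e_j)=\gamma(e_1,e_j)$ for $j>1$, and $s_j=m_{e_1}+\dots+m_{e_j}$. Then
\begin{equation}\label{saw}
\omega(e_k,e_j)=\sgn(j-k)-\frac{\varphi(e_j)-\varphi(e_k)}\pi .
\end{equation}
So $\omega(m,e_j)$ equals $s_{j-1}+s_j-N\varphi(e_j)/\pi$ plus a term depending only on $w$. Up to a factor depending only on $w$, it follows that $q^{\omega(m,e_j)}\{m_{e_j}\}$ equals
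$$e^{-i\varphi(e_j)}\,a(e_j),\qquad\text{where}\quad a(e_j)=q^{2s_j}-q^{2s_{j-1}}.$$

Switch a matching along a cycle of length $2\ell$. By Lemma \ref{loop} and (\ref{saw}), the sum of $\varphi$ over its edges changes by $(\ell-1)\pi$ modulo $2\pi$. Hence $\prod_{e\in M\setminus E_N}e^{-i\varphi(e)}$ is a constant times the sign of the bijection $W'\to B'$ given by $M$. Therefore (\ref{coef}) is a multiple of the determinant of the $W'\times B'$ matrix with entries $\sum_{e=wb}a(e)$.

An edge from $W'$ to a vertex outside $B'$ has $m_e=0$, and so $a(e)=0$. Each row of the matrix therefore sums to $\sum_ja(e_j)=q^{2N}-1=0$, and the determinant vanishes.
\end{proof}

\subsection{The lower bound}
Theorem \ref{dimers}(a) is the case $\nu=2\sin\theta$ of the next statement. It is a planar counterpart of the Bethe lower bound for permanents \cite{Sch,Gu}.

\begin{thm}\label{lower}
Suppose that $\theta\colon E\to[0,\pi]$ makes every vertex of $\G_D$ flat. Then for any positive weights $\nu$,
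$$\log Z(\G_D,\nu)\ge\frac1\pi\sum_e\big(L(\theta_e)+\theta_e\log\nu_e\big).$$
\end{thm}

\begin{proof}
By Birkhoff's theorem $\theta/\pi$ is a convex combination of perfect matchings. In particular one exists, and by continuity we may assume that $\theta/\pi$ is rational. Let $N\to\infty$ through values for which $m=(N-1)\theta/\pi$ is integral. The terms of (\ref{Ak}) have modulus one, so at least $A_{N-1}(m)$ tuples of matchings have sum $m$. Hence
$$Z(\G_D,\nu)^{N-1}\ge N^n\prod_e\frac{\nu_e^{m_e}}{\{m_e\}!}.$$
Finally, $\frac1N\log\{m_e\}!$ is a Riemann sum which tends to $-L(\theta_e)/\pi$.
\end{proof}

\section{The upper bound}\label{upperscn}
In this section $\theta$ and $\nu$ satisfy the hypotheses of Theorem \ref{dimers}(b).

\subsection{Reduction to degree three}\label{split}
Let $w$ be a white vertex of degree at least four. Take two consecutive edges at $w$, and let $\alpha$ be the sum of their angles. Move them to a new white vertex $w'$, and join $w$ to $w'$ through a new black vertex $b'$. Give $wb'$ the angle $\alpha$ and $w'b'$ the angle $\pi-\alpha$.

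White vertices and bounded faces remain flat. The partition function is multiplied by $2\sin\alpha$, and by (\ref{id1}) the sum $\sum f_D$ increases by $\log(2\sin\alpha)$. We may therefore assume that every white vertex has degree two or three.

Give the corner between $e$ and $e'$ the angle $\gamma=\theta_e+\theta_{e'}$. The flatness hypotheses are then exactly (\ref{corner}). At a vertex of degree two $\omega$ vanishes. At a vertex of degree three, number the edges $e_1,e_2,e_3$ counterclockwise and put
$$p_j=\frac{\theta_j}\pi,\qquad\bar\nu=\prod_j\nu_j^{p_j},\qquad\Lambda=\frac1\pi\sum_jL(\theta_j),$$
so that $\Lambda+\log\bar\nu=\sum_jf_D(\theta_j)$. Assign to the edges the vectors
$$\xi_1=(1-p_1,-p_2),\qquad\xi_2=(-p_1,1-p_2),\qquad\xi_3=(-p_1,-p_2).$$
Then $\omega(e_1,e_2)=p_3=\det(\xi_1,\xi_2)$, and cyclically. Also, for any $u\in\R^3$,
\begin{equation}\label{dot}
\xi_j\cdot(u_1-u_3,\,u_2-u_3)=u_j-\sum_kp_ku_k.
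\end{equation}

\subsection{A positive representation}
Let $\D$ be the space of entire functions $\psi$ such that, for every $R>0$, the function $e^{R|x|}\psi(x+iy)$ is bounded on $|y|\le R$. Give it the inner product of $L^2(\R)$. For $\xi=(s,t)\in\R^2$ define an operator on $\D$ by
$$(U(\xi)\psi)(z)=e^{s(z-i\pi t/N)}\,\psi(z-2\pi it/N).$$
Direct substitution gives $U(\xi)U(\xi')=q^{\det(\xi,\xi')}U(\xi+\xi')$. A shift of the contour shows that $U(\xi)$ is symmetric. Hence
\begin{equation}\label{form}
\langle\psi,U(\xi)\psi\rangle=\|U(\xi/2)\psi\|^2=\int_\R e^{sx}\,|\psi(x-i\pi t/N)|^2\,dx.
\end{equation}

At a white vertex of degree three, call $(u,\lambda)\in\R^3\times\R$ {\bf attainable} if there are unit vectors $\psi_N\in\D$ such that, for $j=1,2,3$,
\begin{align}
\liminf_{N\to\infty}\ \langle\psi_N,U(\xi_j)\psi_N\rangle&\ge e^{u_j}\nu_j/\bar\nu,\label{first}\\
\limsup_{N\to\infty}\ \frac1N\log\langle\psi_N,U(N\xi_j)\psi_N\rangle&\le\Lambda+\lambda.\label{last}
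\end{align}
This property depends only on the three angles.

\begin{prop}\label{jensen}
Choose an attainable pair $(u^w,\lambda_w)$ at each white vertex of degree three. Regard the $u^w$ as a single function $u$ on $E$, equal to zero at white vertices of degree two. Then
$$\log Z(\G_D-B_0,\nu e^u)\le\sum_ef_D(\theta_e)+\sum_w\lambda_w.$$
\end{prop}

\begin{proof}
Form the algebraic tensor product of one copy of $\D$ for each white vertex of degree three. The assignment
$$X^m\mapsto\bigotimes_wU\Big(\sum_{e\ni w}m_e\xi_e\Big)$$
is a representation of the algebra of section \ref{quantumscn} on this space. Each $X^M$ acts as the square of a symmetric operator, so $\hZ$ is symmetric and positive.

Let $\psi=\bigotimes_w\psi^w_N$ and $\mu_k=\langle\psi,\hZ^k\psi\rangle$. The Cauchy--Schwarz inequalities for $\langle\cdot,\cdot\rangle$ and $\langle\cdot,\hZ\,\cdot\rangle$, applied to $\hZ^j\psi$ and $\hZ^{j+1}\psi$, give $\mu_k^2\le\mu_{k-1}\mu_{k+1}$ for all $k\ge1$. Since $\mu_0=1$, we get $\mu_1^N\le\mu_N$. By Proposition \ref{frob} this says
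$$\sum_{M\in\M}\prod_w\langle\psi^w_N,U(\xi_{M(w)})\psi^w_N\rangle\le\Big(\sum_{M\in\M}\prod_w\langle\psi^w_N,U(N\xi_{M(w)})\psi^w_N\rangle\Big)^{1/N},$$
where $M(w)$ is the edge of $M$ at $w$.

Let $N\to\infty$. The number of terms is fixed, so (\ref{first}) and (\ref{last}) give
$$\sum_{M\in\M}\prod_w\nu_{M(w)}e^{u_{M(w)}}\le\exp\sum_w(\Lambda_w+\log\bar\nu_w+\lambda_w).$$
Here $w$ runs over the vertices of degree three. A white vertex of degree two has two edges of equal weight, and by (\ref{id1}) it contributes equally to both sides of the assertion.
\end{proof}

\subsection{Trial functions}\label{trial}
Theorem \ref{dimers}(b) follows from Proposition \ref{jensen} and part (i) of the next lemma. Part (ii) says that the weights can be moved to first order at a cost of smaller order. It will settle the case of equality.

\begin{lemma}\label{triangle}
(i) The pair $(0,0)$ is attainable.

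(ii) Let $\sum_jp_ju_j=0$ and $\eps>0$. For all sufficiently small $\delta>0$, the pair consisting of the vector $(\delta u_j-\eps\delta)_{j=1,2,3}$ and the number $\eps\delta$ is attainable.
\end{lemma}

\begin{proof}
(i) Let $S$ be the strip $\theta_2-\pi\le\Im z\le\theta_2$, which has the real axis in its interior. For $z=x+iy\in S$, the point $\zeta=e^{z-i\theta_2}$ lies in the closed lower half-plane. Take the branch of the dilogarithm $\Li(\zeta)=-\int_0^\zeta\log(1-t)\,dt/t$ which is continuous there, and put
$$h(z)=p_1z+\frac1{\pi i}\Li(\zeta),\qquad H=\Re h,\qquad\phi_N(z)=e^{-z^2+Nh(z)/2}.$$
Differentiating, we find
$$H_x=p_1-\frac1\pi\arg(1-\zeta),\qquad H_y=-\frac1\pi\log|1-\zeta|,$$
with $\arg(1-\zeta)\in[0,\pi]$. So $H$ grows at most linearly, and $\phi_N$ has Gaussian decay in $S$.

The function $\phi_N$ is not entire, but its convolutions with Gaussians lie in $\D$. By Cauchy's theorem such a convolution can be computed along any horizontal line of $S$. As the Gaussian narrows, it therefore converges to $\phi_N$ on that line, in every exponentially weighted $L^2$ norm. The integrals (\ref{form}) for $\xi=0$, $\xi_j$ and $N\xi_j$ involve only lines in $S$. It is thus enough to verify (\ref{first}) and (\ref{last}) for $\phi_N/\|\phi_N\|$, reading the inner products as these integrals.

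For $N\xi_1$ and $N\xi_3$ the line is the upper edge of $S$. There $\zeta=e^x$ and $H=p_1x-\max(x,0)$. For $N\xi_2$ it is the lower edge, where $\zeta<0$ and $H=p_1x$. In all three cases $sx+H\le0$, where $s$ is the first coordinate of $\xi_j$. Hence
\begin{equation}\label{edge}
\langle\phi_N,U(N\xi_j)\phi_N\rangle=O(1).
\end{equation}

For real $z=x$, the triangle $0,1,\zeta$ has angle $\theta_2$ at $0$ and angle $\alpha=\arg(1-\zeta)$ at $1$. Thus $e^x=\sin\alpha/\sin(\alpha+\theta_2)$, and $\alpha$ increases from $0$ to $\pi-\theta_2$. So $H_{xx}<0$ on $\R$, and the maximum of $H$ on $\R$ is at the point $x_0$ where $\alpha=\theta_1$. Put $r_0=-\pi H_y(x_0)$. The law of sines gives
$$x_0=\log(\nu_1/\nu_3),\qquad r_0=\log(\nu_2/\nu_3).$$
Moreover
\begin{align*}
\pi H(x_0)&=\theta_1x_0-\int_{-\infty}^{x_0}\alpha\,dx=\int_0^{\theta_1}\log\frac{\sin\alpha}{\sin(\alpha+\theta_2)}\,d\alpha\\
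&=-L(\theta_1)+L(\theta_1+\theta_2)-L(\theta_2)=-\pi\Lambda.
\end{align*}
By Laplace's method, $\|\phi_N\|^2=e^{-N\Lambda+o(N)}$. Together with (\ref{edge}) this gives (\ref{last}) with $\lambda=0$.

The probability measures $|\phi_N|^2dx/\|\phi_N\|^2$ concentrate at $x_0$. Uniformly near $x_0$,
$$|\phi_N(x-i\pi t/N)|^2/|\phi_N(x)|^2\to e^{-\pi tH_y(x)}.$$
So the lower limit in (\ref{first}) is at least $\exp(\xi_j\cdot(x_0,r_0))$. By (\ref{dot}) this equals $\nu_j/\bar\nu$.

\smallskip
(ii) By (i) we may assume $u\ne0$. Take $z_1\in S$ with $z_1\ne x_0$, and put
$$\beta(z)=\frac{z-z_1}{z-z_1-2\pi i}.$$
This is holomorphic on $S$, and $|\beta|\le1$ there. For small $\eta>0$ we repeat the argument with $\beta^{\lceil\eta N/2\rceil}\phi_N$ in place of $\phi_N$. The bound (\ref{edge}) persists. In the rest of the argument $H$ is replaced by $H^\eta=H+\eta\log|\beta|$.

Since $H^\eta\le H$ and $H^\eta(x_0)\to H(x_0)$, all maxima of $H^\eta$ on $\R$ tend to $x_0$ as $\eta\to0$. As $H_{xx}(x_0)<0$, for small $\eta$ there is a unique maximum $x_\eta$, and it depends smoothly on $\eta$. Put $r_\eta=-\pi H^\eta_y(x_\eta)$. We have $H^\eta(x_\eta)\ge-\Lambda+\eta\log|\beta(x_0)|$. The argument of (i) thus shows that the pair
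\begin{equation}\label{pair}
\Big(\big(\xi_j\cdot(x_\eta-x_0,\,r_\eta-r_0)\big)_j,\ -\eta\log|\beta(x_0)|\Big)
\end{equation}
is attainable.

Let $\kappa=\beta'(x_0)/\beta(x_0)$. The derivatives of $x_\eta$ and $r_\eta$ at $\eta=0$ are
$$\dot x=-\frac{\Re\kappa}{H_{xx}(x_0)},\qquad\dot r=\pi\Im\kappa-\pi H_{xy}(x_0)\,\dot x.$$
So $(\dot x,\dot r)=T\kappa$ for an invertible real-linear map $T\colon\C\to\R^2$ which does not depend on $z_1$. Define $\kappa_0\ne0$ by $T\kappa_0=(u_1-u_3,u_2-u_3)$. For small $d>0$ choose
$$z_1=x_0-d/\kappa_0,\qquad\eta=d\delta.$$
Then $\kappa=\kappa_0/d+O(1)$. By (\ref{dot}), the vector in (\ref{pair}) has entries $\delta u_j+O(d\delta)+O_d(\delta^2)$. The number in (\ref{pair}) is $O(\delta\,d\log(1/d))$. Taking first $d$ and then $\delta$ small makes both errors at most $\eps\delta$.
\end{proof}

\section{The Laplacian}\label{lapscn}
\subsection{Superposition}
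Let $\G_T$ be as in Theorem \ref{finite}, with $m$ edges, and draw it on the sphere. Let $\G_D$ be the superposition of $\G_T$ and its dual. Its black vertices are the vertices and faces of $\G_T$, and its white vertices are the edges of $\G_T$. Give the two halves of an edge $e$ the angle $\theta_e$, and the two halves of its dual the angle $\frac\pi2-\theta_e$.

Every white vertex is flat. Every face of $\G_D$ is a quadrilateral whose angles have the form $\theta,\frac\pi2-\theta,\theta',\frac\pi2-\theta'$, so every face is flat too. Thus the hypotheses of Theorem \ref{dimers}(b) hold, whatever the conductances. Let $\Theta_b$ be the sum of the angles at a black vertex $b$. Then $\Theta_b=\pi$ exactly when $b$ is a flat vertex or flat face of $\G_T$.

Choose any face of $\G_D$ as the outer face, and let $B_0=\{v_0,f_0\}$ be its two black vertices. Temperley's bijection \cite{KPW} identifies the perfect matchings of $\G_D-B_0$ with the spanning trees of $\G_T$. A matching contains half of $e$ when $e$ is in the tree, and half of the dual edge otherwise. Therefore
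$$Z(\G_D-B_0)=\detp\Delta\cdot\prod_e2\cos\theta_e.$$
Theorem \ref{dimers}(b) and (\ref{id2}) now give $\log\detp\Delta\le\sum_ef_T(\theta_e)$.

\subsection{The case of equality}
\begin{lemma}\label{gain}
For a function $g$ from the black vertices to $\{-1,0,1\}$, put
$$D(g)=\sum_{b\notin B_0}g_b-\frac1\pi\sum_bg_b\Theta_b.$$
For every $\eps>0$ there is a $\delta>0$, depending only on $\eps$ and on a finite set containing the values of $\theta$, such that
$$\log\detp\Delta\le\sum_ef_T(\theta_e)-\delta\big(D(g)-4\eps m\big).$$
\end{lemma}

\begin{proof}
Split each white vertex as in section \ref{split}. This gives $2m$ white vertices of degree three. Put $g=0$ on the new black vertices. For an edge $e=wb$ let
$$u_e=g_b-\sum_{e'=wb'}p_{e'}g_{b'},$$
the sum being over the three edges at $w$. Then $\sum_{e\ni w}p_eu_e=0$ for every $w$, and $\sum_{e\in M}u_e=D(g)$ for every $M\in\M$.

There are only finitely many possibilities for the angles and the values of $u$ at a white vertex. So a single $\delta$ serves in Lemma \ref{triangle}(ii) at all of them. The weights $\nu e^{\delta u-\eps\delta}$ multiply the partition function by $\exp(\delta D(g)-2m\eps\delta)$, and $\sum_w\lambda_w=2m\eps\delta$. Now apply Proposition \ref{jensen}.
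\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Take $g=-1$ at $v_0$ and $g=0$ elsewhere. Then $D(g)=\Theta_{v_0}/\pi>0$. Apply Lemma \ref{gain} with $4\eps m<D(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{periodic}]
The inequality follows by applying Theorem \ref{finite} to the subgraphs $\HH_n$.

Suppose that some vertex or face $b$ of $\G_T$ is not flat. On $\HH_n$ put $g=\sgn(\pi-\Theta_b)$ at each translate of $b$ which is not in $B_0$ and has all its edges in $\HH_n$. Put $g=0$ elsewhere. By periodicity and the F\o lner property there is an $a>0$ such that $D(g)\ge a\,m_n$ for large $n$, where $m_n\ge|\HH_n|-1$ is the number of edges of $\HH_n$. Lemma \ref{gain} with $\eps=a/8$ improves the bound by $\delta a\,m_n/2$, with $\delta$ independent of $n$. So the inequality is strict in the limit.

Suppose instead that all vertices and faces are flat. Replace each edge by a unit rhombus of half-angle $\theta_e$. The rhombi form a complete, simply connected flat surface, which is isometric to the plane. This is an isoradial embedding. Conversely, in an isoradial embedding all vertices and faces are flat. In this case equality is Kenyon's formula. With our definition of $\deto\Delta$ it follows from Theorem \ref{nonperiodic}, applied to cycles which stay within a bounded distance of the boundaries of large squares.
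\end{proof}

\section{Nonperiodic isoradial graphs}\label{isoscn}
We first allow a boundary in Theorem \ref{lower}.

\begin{lemma}\label{double}
Let $\HH$ be a finite connected bipartite planar graph with angles $\theta_e\in[0,\pi]$, and let $J$ be a nonempty set of vertices on its outer face. Suppose that all vertices outside $J$ are flat, and that $\vartheta_v=\pi-\sum_{e\ni v}\theta_e\ge0$ for $v\in J$. Then for any positive weights $\nu$ on the edges and $\rho$ on $J$,
\begin{align*}
\log\sum_{I\subset J}Z(\HH-I,\nu)\prod_{v\in I}\rho_v\ \ge\ &\frac1\pi\sum_e\big(L(\theta_e)+\theta_e\log\nu_e\big)\\
&+\frac1\pi\sum_{v\in J}\Big(\frac12L(\vartheta_v)+\vartheta_v\log\rho_v\Big).
\end{align*}
\end{lemma}

\begin{proof}
Take a mirror image of $\HH$ with the colours exchanged. Join each $v\in J$ to its image by an edge of angle $\vartheta_v$ and weight $\rho_v^2$. The result is bipartite and planar, and all its vertices are flat. Its partition function is $\sum_I\big(Z(\HH-I,\nu)\prod_{v\in I}\rho_v\big)^2$, which is at most the square of the sum in the statement. Apply Theorem \ref{lower}.
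\end{proof}

\begin{proof}[Proof of Theorem \ref{nonperiodic}]
We begin with the bipartite statement. Lemma \ref{double}, with $J$ the vertex set of $C$ and $\rho\equiv1$, gives
$$\log Z^{\rm free}\ge\sum_{e\in\HH}f_D(\theta_e)-\frac{0.51}{2\pi}|C|.$$

For the upper bound fix $I$ and delete its white vertices from $\HH$. At each remaining white vertex $v$ of $C$ with $\vartheta_v>0$, attach a pendant edge of angle $\vartheta_v$ outside $C$. Let $B_0$ consist of the new endpoints and the black vertices of $I$. No cycle of $\HH$ has a vertex of $C$ strictly inside it. So in each component of the new graph the bounded faces are faces of $\HH$, and the vertices of $B_0$ lie on the outer face. Theorem \ref{dimers}(b) applies to each component. The deleted edges have $f_D>0$, and there are at most $|C|/2$ new edges. Hence
$$\log Z(\HH-I)\le\sum_{e\in\HH}f_D(\theta_e)+\frac{|C|}4\log2.$$
There are $2^{|C|}$ sets $I$, and $\frac54\log2<1$. This proves the bipartite statement.

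For the Laplacian, the first inequality is Theorem \ref{finite}. Let $\HH_D$ be the superposition of $\HH$ and its dual, with the vertex of the outer face deleted, and with the angles of section \ref{lapscn}. Give the halves of an edge $e$ weight $c_e$, and give dual half-edges weight $1$. Let $J$ consist of the $2|C|$ vertices of $\HH_D$ on $C$. Put $\rho=1$ at its black vertices and $\rho=c_e$ at the white vertex of $e\in C$, where $\vartheta=\frac\pi2-\theta_e$.

We claim that each term of the sum in Lemma \ref{double} is at most $\detp\Delta_\HH$. This is Temperley's argument. In a matching of $\HH_D-I$, each bounded face of $\HH$ points across the edge to which it is matched. These arrows form no cycle: by Euler's formula a cycle would enclose an odd number of vertices of $\HH_D$, none of them in $J$. So they form a spanning tree of the dual graph. The edges they do not cross form a spanning tree of $\HH$, whose weight is that of the matching times $\prod_{v\in I}\rho_v$. The tree and $I$ determine the matching, because a forest has at most one perfect matching. This proves the claim.

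Lemma \ref{double} now gives
\begin{align*}
\log\detp\Delta_\HH+2|C|\log2\ \ge\ &\sum_{e\in\HH}f_T(\theta_e)+\frac1{2\pi}\sum_{v\in C}L(\vartheta_v)\\
&+\sum_{e\in C}\Big(\big(\frac12-\frac{\theta_e}\pi\big)\log c_e-\frac1{2\pi}L\big(\frac\pi2-\theta_e\big)\Big).
\end{align*}
Since $2\log2+0.51/\pi<2$, the second inequality follows.
\end{proof}

\section{Spanning trees and dimers}\label{countscn}
\subsection{Extremal counts}
\begin{proof}[Proof of Corollary \ref{counts}]
We may assume that the graphs are connected and have an edge. Part (i) is Theorem \ref{finite} with $\theta\equiv\pi/4$.

For (ii) take $\theta\equiv\pi/6$. Each spanning tree has weight $3^{-(n-1)/2}$, and there are at most $3n$ edges. So the logarithm of the number of trees is less than
$$\frac n2\log3+3nf_T\big(\frac\pi6\big)=\frac{6n}\pi\Big(L\big(\frac\pi6\big)+L\big(\frac\pi3\big)\Big)=\frac{15n}\pi L\big(\frac\pi3\big).$$
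By Theorem \ref{nonperiodic}, large pieces of the square and triangular lattices attain the exponential rates in (i) and (ii).

Part (iii) is Theorem \ref{lower} with $\theta\equiv\pi/d$ and $\nu\equiv1$. For optimality take a large piece $\HH$ of the honeycomb ($d=3$) or of the square lattice ($d=4$), bounded by a cycle $C$. Join each vertex of $C$ to its copy in a mirror image of $\HH$ by as many edges as are needed to restore degree $d$. This graph has $2n$ vertices, where $n=|\HH|$. It has at most $d^{|C|}(Z^{\rm free})^2$ perfect matchings, where $Z^{\rm free}$ is computed with unit weights. Each matching counted by $Z^{\rm free}$ has $n/2+O(|C|)$ edges. After rescaling the weights, Theorem \ref{nonperiodic} therefore gives $2\log Z^{\rm free}=\frac d\pi L(\frac\pi d)n+O(|C|)$.
\end{proof}

\subsection{Entropy and volume}
Consider any random spanning tree of a finite connected planar graph, and write the probability of an edge $e$ as $2\theta_e/\pi$. By the Gibbs variational principle, Theorem \ref{finite} and continuity, its entropy is at most
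$$\frac2\pi\sum_e\Big(L(\theta_e)+L\big(\frac\pi2-\theta_e\big)\Big).$$
In the periodic isoradial case this expression is the entropy, and it is $1/2\pi$ times the volume of the ideal polyhedron of \cite{K02}. Theorem \ref{lower} bounds dimer partition functions from below by volumes of the same kind.

The Vol-Det conjecture \cite{CKP,CK} asks for a different lower bound on the number of spanning trees, in terms of the hyperbolic volume of the associated alternating link. We have not proved it. It would follow from Theorem \ref{lower} if that volume were always less than the maximum of $2\sum_eL(\theta_e)$ over the angle functions which make every vertex of $\G_D-B_0$ flat.

\begin{thebibliography}{99}
\bibitem{AK} J. E. Andersen, R. Kashaev, A TQFT from quantum Teichm\"uller theory, {\it Comm. Math. Phys.} {\bf 330} (2014).
\bibitem{BdTR} C. Boutillier, B. de Tili\`ere, K. Raschel, The $Z$-invariant massive Laplacian on isoradial graphs, {\it Invent. Math.} {\bf 208} (2017).
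\bibitem{BS} K. Buchin, A. Schulz, On the number of spanning trees a planar graph can have, {\it ESA 2010}; arXiv:0912.0712.
\bibitem{BP} R. Burton, R. Pemantle, Local characteristics, entropy and limit theorems for spanning trees and domino tilings via transfer-impedances, {\it Ann. Probab.} {\bf 21} (1993).
\bibitem{CK} A. Champanerkar, I. Kofman, Geometric bounds for spanning tree entropy of planar lattice graphs, arXiv:2505.05688.
\bibitem{CKP} A. Champanerkar, I. Kofman, J. Purcell, Geometrically and diagrammatically maximal knots, {\it J. London Math. Soc.} {\bf 94} (2016); arXiv:1411.7915.
\bibitem{DS} F. David, J. Scott, Perturbing isoradial triangulations, arXiv:2111.13560.
\bibitem{dT} B. de Tili\`ere, Partition function of periodic isoradial dimer models, {\it Probab. Theory Related Fields} {\bf 138} (2007).
\bibitem{DKOPT} D. Douglas, R. Kenyon, N. Ovenhouse, S. Panitch, S. Tata, A quantum $N$-dimer model, arXiv:2510.07543.
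\bibitem{GK} A. Goncharov, R. Kenyon, Dimers and cluster integrable systems, {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 46} (2013).
\bibitem{Gu} L. Gurvits, Unleashing the power of Schrijver's permanental inequality with the help of the Bethe approximation, {\it Electron. Colloq. Comput. Complexity} (2011).
\bibitem{KM} R. Kashaev, M. Mari\~no, Operators from mirror curves and the quantum dilogarithm, {\it Comm. Math. Phys.} {\bf 346} (2016).
\bibitem{K96} R. Kenyon, Tiling a rectangle with the fewest squares, {\it J. Combin. Theory Ser. A} {\bf 76} (1996); arXiv:math/9411215.
\bibitem{K02} R. Kenyon, The Laplacian and $\bp$ operators on critical planar graphs, arXiv:math-ph/0202018; {\it Invent. Math.} {\bf 150} (2002).
\bibitem{KO} R. Kenyon, A. Okounkov, Planar dimers and Harnack curves, {\it Duke Math. J.} {\bf 131} (2006).
\bibitem{KPW} R. Kenyon, J. Propp, D. Wilson, Trees and matchings, {\it Electron. J. Combin.} {\bf 7} (2000).
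\bibitem{LGJ} A. Lafay, A. Gainutdinov, J. Jacobsen, $U_q(\mathfrak{sl}_n)$ web models and $\Z_n$ spin interfaces, arXiv:2101.00282.
\bibitem{Ly} R. Lyons, Asymptotic enumeration of spanning trees, {\it Combin. Probab. Comput.} {\bf 14} (2005).
\bibitem{MOY} H. Murakami, T. Ohtsuki, S. Yamada, Homfly polynomial via an invariant of colored plane graphs, {\it Enseign. Math.} {\bf 44} (1998).
\bibitem{Ro} L.-H. Robert, A new way to evaluate MOY graphs, arXiv:1512.02370.
\bibitem{Sch} A. Schrijver, Counting 1-factors in regular bipartite graphs, {\it J. Combin. Theory Ser. B} {\bf 72} (1998).
\bibitem{St} A. Stoimenow, Maximal determinant knots, {\it Tokyo J. Math.} {\bf 30} (2007).
\end{thebibliography}

\end{document}
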